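\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheoremstyle{dash}{3mm}{2mm}{\itshape}{}{\scshape}{. ---}{.5em}{}
\theoremstyle{dash}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\sK}{\mathsf K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{The determinant equation in large sets of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an inverse theorem for the equation $ad\pm bc=h$ with an arbitrary
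bounded weight on each of the four variables. If the weighted number of
solutions in a box shows no cancellation, then every weight correlates, on a
progression of bounded difference, with a function $\chi(n)n^{it}$, where the
modulus of $\chi$ divides $h$. No multiplicativity is assumed, and there is no
averaging over $h$ or over the box. The integer $h$ may be fixed, or may be as
large as the products if it satisfies a mild condition that holds for all
primes. We deduce an asymptotic formula for the number of solutions in any four
dense sets free of these correlations, and apply it to S\'ark\"ozy's question
on gaps in product sequences.
\end{abstract}
\maketitle

\section{Introduction}

Let $h$ be a non-zero integer. The number of solutions of
\begin{equation}\label{eq}
ad\pm bc=h,\qquad 1\le a,b\le X,\quad 1\le c,d\le Y,
\end{equation}
is well understood when the variables run over \emph{intervals}. This is a form
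of the additive divisor problem; see \cite{CM} for a formula uniform in $h$.

Much less is known when they run over \emph{arbitrary} large sets. Cilleruelo,
Ramana and Ramar\'e \cite{CRR} showed that sets $A$, $B$ of densities $\alpha$,
$\beta$ determine $\gg_\eps(\alpha\beta)^{1+\eps}XY$ quotients. They concluded
that $ad-bc$ takes some small non-zero value with $a,b\in A$ and $c,d\in B$.
Their pigeonhole argument cannot tell which values are taken, or how often. For
a given $h$, Duke, Friedlander and Iwaniec \cite{DFI} and Bettin and Chandee
\cite{BC} count solutions, with a power saving, when two of the variables carry
arbitrary weights and the other two carry smooth weights.

Here all four weights are arbitrary. Put
$s(h)=\prod_{p\mid h}(1-p^{-1/2})^{-1}$, and call $h$ \emph{$L$-tame} if
$s(h)\le L$ and no square exceeding $L^2$ divides $h$. Any fixed $h$ is
$L$-tame for some $L$, every prime is $4$-tame, and the integers that are not
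$L$-tame have upper density $O(1/L)$. Given $h,X,Y$, call a function $f$ on the
integers in $[1,Z]$ \emph{$K$-structured} if
\[
\Big|\sum_{n\in P}f(n)\chi(n)n^{it}\Big|\ge \frac ZK
\]
for some arithmetic progression $P\subset[1,Z]$ of difference at most $K$, some
Dirichlet character $\chi$ of modulus dividing $h$, and some real $t$ with
$|t|\le KXY/|h|$. Our main result is the following.

\begin{thm}\label{main}
For any $\eps>0$ and $L\ge1$ there is a $K$ with the following property. Let
$X,Y\ge1$ satisfy $X^{2/3}\le Y\le X^{3/2}$ and let $h$ be $L$-tame. Let
$f_1,f_2$ be functions on the integers in $[1,X]$ and $f_3,f_4$ functions on
those in $[1,Y]$, all of modulus at most $1$. If, for one choice of sign,
\[
\Big|\sum_{ad\pm bc=h}f_1(a)f_2(b)f_3(c)f_4(d)\Big|\ge\eps XY,
\]
then each of $f_1,f_2,f_3,f_4$ is $K$-structured.
\end{thm}

The trivial bound for this sum is $O_L(XY)$. The sum is a shifted convolution
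of two arbitrary bilinear forms, so Theorem \ref{main} is an analogue of the
two-point Elliott conjecture for such forms. For multiplicative functions,
two-point correlations were treated with logarithmic averaging by Tao \cite{Ta}
and Helfgott and Radziwi\l\l{} \cite{HR}, and recently without it in \cite{O1};
see also \cite{O2} and Walsh \cite{Wa}. Those arguments start from the known
behaviour of the functions under multiplication by primes. We have no such
hypothesis, and we do not use their results. Our theorem is qualitative: we
give no bound for $K$.

The proof occupies Sections 2 to 5 and runs as follows. Summing over $b$ and
$c$ leaves a bilinear form in $f_1,f_4$ whose matrix has the shape $G(ad)$. We
show that the norm of such a matrix hardly changes when the ranges $X,Y$ are
replaced by $X/T,TY$. After this change, one column of
$\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)$ can be added $T$ times
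to the other, and the Cauchy--Schwarz inequality replaces $h$ by an average
over the determinants $jh$, $j\le T$. The price is a congruence modulo $j$,
which we remove by exchanging prime factors between $a$ and $d$, and between
$b$ and $c$. What remains is a question about the quotients $a/c$ in short
intervals. We answer it by the method of Matom\"aki and Radziwi\l\l{}
\cite{MR}. The factorisation which that method needs is supplied by the same
invariance of norms.

Several ingredients come from elsewhere. Working with quotients rather than
products is the point of view of \cite{CRR}. Passing from one shift to many and
then removing a congruence is the plan of \cite{Ta}, and we understand that a
related Cauchy--Schwarz step over divisors is used in \cite{O2}. Lemma
\ref{div} follows the Fourier method of Maier and Tenenbaum \cite{MT}, and the
duality argument in Proposition \ref{model} is that of \cite{Go,RTTV}.
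Proposition \ref{fact} was suggested by the inverse theorem of \cite{BKLM} for
product spaces.

Theorem \ref{main} gives the expected count in any sets free of structure.

\begin{thm}\label{count}
For any $\eps>0$ and $L\ge1$ there is a $K$ with the following property. Let
$X,Y,h$ be as above and let $A_1,\dots,A_4$ be subsets of the ranges of
$a,b,c,d$. Suppose that, for some $\alpha_i\in[0,1]$, none of the functions
$1_{A_i}-\alpha_i$ is $K$-structured. Then the number of solutions of
\eqref{eq} in $A_1\times\dots\times A_4$ differs by at most $\eps XY$ from
$\alpha_1\alpha_2\alpha_3\alpha_4$ times the number of all solutions.
\end{thm}

For instance, every large prime $p$ has the expected number of representations
$ad+bc$ with $a,b,c,d\le2\sqrt p$ in four given irrational Beatty sequences.
Theorem \ref{main} also shows that, for fixed $h\neq0$,
\begin{equation}\label{mob}
\sum_{\substack{a,b,c,d\le X\\ ad-bc=h}}\mu(a)f_2(b)f_3(c)f_4(d)=o(X^2)
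\end{equation}
uniformly over \emph{all} $f_2,f_3,f_4$ of modulus at most $1$.

The next result, proved in Section 6, shows that both the large values of $t$
and the characters are needed in Theorem \ref{main}.

\begin{thm}\label{ex}
Let $P$ denote any progression of bounded difference in $[1,X]$.

\textup{(i)} There is a $\delta>0$ such that, for $t=\delta X^2$ and $X$ large,
the sum of $(ad/bc)^{it}$ over the solutions of $ad-bc=1$ in $[1,X]$ has
modulus $\gg X^2$. Yet $\sum_{n\in P}n^{i(t+t')}=o(X)$ for $|t'|\le t/2$.

\textup{(ii)} Let $p\equiv3\pmod4$ be prime and $X=2\sqrt p$. There is a set
$A\subset[1,X]$ with $|A\cap P|=|P|/2+o(X)$ in which $ad+bc=p$ has no solution.
\end{thm}

In Section 7 we return to the question of S\'ark\"ozy \cite{Sa} on small gaps
in the product sequence $\cA.\cB$ of two sequences of densities $\alpha$ and
$\beta$. For $\cA=\cB$, gaps $O(\alpha^{-4})$ and $O(\alpha^{-3})$ were found
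by B\'erczi and by S\'andor; see \cite{CL}. The bound of \cite{CRR} is
$O_\eps((\alpha\beta)^{-1-\eps})$. If one of the sequences has no structure,
then its density plays no role and we obtain the exact bound.

\begin{thm}\label{gap}
Let $\alpha>0$. Suppose that the sequence $\cA$ satisfies, for all fixed $r,q$,
\[
\sum_{n\le X,\ n\equiv r\ (\mathrm{mod}\ q)}(1_\cA(n)-\alpha)n^{it}=o(X)
\qquad\text{uniformly for }|t|\le X^3 .
\]
Let $\cB$ be any sequence of upper asymptotic density $\beta>0$. Then
infinitely many gaps between consecutive terms of $\cA.\cB$ are at most
$1/\beta$.
\end{thm}

Taking for $\cB$ the multiples of an integer shows that $1/\beta$ cannot be
lowered. We do not decide whether the bound $O(1/\alpha\beta)$ holds for two
arbitrary sequences.

We write $[X]$ for the set of integers in $[1,X]$, $\E$ for an average, and
$\log_2$, $\log_3$ for iterated logarithms. Functions on $[X]$ are extended by
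zero, and \emph{$1$-bounded} means of modulus at most $1$. In Sections 2 to 5 a
parameter $N$ tends to infinity, \emph{fixed} means independent of $N$, and
\[
XY=N^{1+o(1)},\qquad \min(X,Y)\ge N^{2/5-o(1)},\qquad z=\exp(\sqrt{\log N}).
\]
Statements there are made for large $N$. An integer is \emph{smooth} if all its
prime factors are at most $z$, and \emph{rough} if none is. For a set $B$ of
primes, $n_B$ is the largest divisor of $n$ composed of primes of $B$, and $n$
is \emph{$B$-free} if $n_B=1$. We write $n_k$ for $n_B$ when $B$ is the set of
primes dividing $k$. Finally, $\cS_k^\pm$ is the set of solutions of \eqref{eq}
with $k\ne0$ in place of $h$, and $\cS_k=\cS_k^-$. Exchanging the rows or the
columns of the matrix preserves \eqref{eq}, up to the sign of $h$ and the order
of $X,Y$. We call this \emph{symmetry}.

\section{Solutions and Divisors}

The function $s(k)$ is submultiplicative and has bounded moments of every
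order. It is at least $|k|/\varphi(|k|)$ and at least $\sum_{e\mid k}1/e$.
Expanding its Euler product gives
\begin{equation}\label{kpart}
\E_{n\in[T]}\,n_k^{1/2}\le s(k).
\end{equation}

\begin{lem}\label{sol}
\textup{(i)} For fixed $0<\theta\le1$, the equation $xd-yb=k$ has
$O(\theta s(k)XY)$ integer solutions with $|x|\le\theta X$, $|y|\le\theta Y$,
$|b|\le X$, $|d|\le Y$.

\textup{(ii)} There are $O(\eta^{1/2}s(k)^2XY)$ points of $\cS_k^\pm$ with a
given co-ordinate in a given subset of density at most $\eta$ of its range.

\textup{(iii)} There are $O(XY/e)$ points of $\cS_k^\pm$ with $\gcd(a,c)=e$ or
$\gcd(b,d)=e$, and none unless $e\mid k$.
\end{lem}

\begin{proof}
The solutions with $xy=0$ number $O((X+Y)N^{o(1)})$. Otherwise $e=\gcd(x,y)$
divides $k$, and the solutions $(b,d)$ differ by multiples of $(x,y)/e$. Their
number is
\[
\ll e/\max(|x|/X,|y|/Y)\le e\,(X/|x|)^{1/4}(Y/|y|)^{3/4}.
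\]
The sum of this over multiples $x,y$ of $e$ is $O(\theta XY/e)$, which gives
(i) and (iii). Summing over $y$ and $e$ only, we find
$O(Y(X/a)^{1/4}\tau(\gcd(a,k)))$ points with a given $a$. The mean square of
$(X/a)^{1/4}\tau(\gcd(a,k))$ is $\ll\sum_{e\mid k}\tau(e^2)/e\le s(k)^3$. Now
(ii) follows by Cauchy--Schwarz and symmetry.
\end{proof}

For a set $B$ of primes not exceeding $y$, let
$\pi_B(u)=u^{-1}\prod_{p\in B}(1-1/p)$. This is a probability measure on the
integers composed of primes of $B$, and under it $\E\log u\ll\log y$. If
$y\le z$ and $x\ge N^{1/4}$, the fundamental lemma of the sieve
\cite[Ch.~6]{IK} gives
\begin{equation}\label{fl}
|\{n\le x:n_B=1\}|=(1+O(1/\log N))\,\pi_B(1)\,x .
\end{equation}
Hence, for $a$ uniform in $[X]$, the law of $a_B$ is within
$O((\log N)^{-1/2})$ of $\pi_B$ in total variation. In particular, the parts of
$a$ on disjoint sets of primes up to $z$ are independent, up to this error.

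\begin{lem}\label{div}
There is an absolute $\kappa>0$ with the following property. Let $\ell=\log y$
be large. Let $B$ be a set of primes up to $y$ that contains those in
$(\exp(\ell^{1/20}),y]$, apart from a set with sum of reciprocals at most $1$.
Let $u,v$ be independent with law $\pi_B$, and put $m=uv$. For each $m$ let
$\phi_m$ be a $1$-bounded, $1$-Lipschitz function on $\mathbb R$.

\textup{(i)} If $|\sigma|\le\sqrt\ell$, then
$\E\phi_m(\log u+\sigma)=\E\phi_m(\log u)+O(\ell^{-\kappa})$.

\textup{(ii)} If $\chi$ is a non-principal character, then
$\E\chi(u)\phi_m(\log u)\ll_\chi\ell^{-\kappa}$.

\textup{(iii)} Let $1\le D\le\ell^{1/100}$. With probability
$1-O(D^{-\kappa})$, at most $D^2\tau(m)/\ell$ divisors $u'$ of $m$ satisfy
$|\log(u'/u)|\le1$.
\end{lem}

\begin{proof}
Given $m$, the integer $u$ is uniform among the divisors of $m$. Put
$F_\chi(t)=\E_{u\mid m}\chi(u)u^{it}$, so that
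\[
|F_\chi(t)|^2\le\prod_{p\,\|\,m}\tfrac12\big(1+\Re\,\chi(p)p^{it}\big).
\]
The events $p\,\|\,m$, for $p\in B$, are independent and have probabilities
$2/p+O(1/p^2)$. For $0\le r\le r_1=\lfloor0.95\log\ell\rfloor$, let $B_r$
consist of the primes of $B$ exceeding $\exp(\ell\ee^{-r})$, and let $\omega_r$
count those with $p\,\|\,m$. Its mean is $2r+O(1)$. Let $\mathcal G$ be the
event that $\omega_r\ge3r/2$ for all integers $r$ with
$\lfloor\log D\rfloor\le r\le r_1$. By Chernoff's inequality, $\mathcal G$ has
probability $1-O(D^{-\kappa})$.

Let $|t|\le\ell$. The prime number theorem with its classical error term gives
$\sum_{p\in B_r}\chi(p)p^{it-1}\ll_\chi1$ if $\chi$ is non-principal, and also
if $\chi=1$ and $|t|\ge\ee^r/\ell$. In these cases, for
$r\ge\lfloor\log D\rfloor$,
\[
\E1_{\mathcal G}|F_\chi(t)|^2
\le(\tfrac32)^{-3r/2}\,\E\prod_{p\in B_r,\ p\,\|\,m}
\tfrac34\big(1+\Re\,\chi(p)p^{it}\big)
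\ll(\tfrac32)^{-3r/2}\ee^{-r/2}\le\ee^{-1.1r}.
\]
Taking $r$ as large as is allowed, we obtain
\begin{equation}\label{four}
\E1_{\mathcal G}\int_{D/\ell\le|t|\le D}|F_1|^2\,dt
+\E1_{\mathcal G}\int_{|t|\le D}|F_\chi|^2\,dt
\ll \frac{D^{-1/10}}\ell+\frac{D}{\ell^{1.045}}\ll\frac{D^{-1/10}}\ell
\end{equation}
for non-principal $\chi$. The proportion of pairs of divisors of $m$ with
$|\log(u'/u)|\le1$ is $\ll\int_{-1}^1|F_1|^2$. Its mean on $\mathcal G$ is thus
$O(D/\ell)$, and Markov's inequality gives (iii).

For (i) and (ii) take $D=\ell^{1/100}$. Convolving $\phi_m$ with the Fej\'er
kernel with spectrum $[-D,D]$ changes it by $O(D^{-1/2})$. Given $m$, the
quantity to be estimated then becomes $\int\phi_m\rho_m$. Here $\rho_m$ is the
convolution of that kernel with a measure of total variation at most $2$ on
$[-\sqrt\ell,\log m+\sqrt\ell]$. The Fourier transform of this measure is
$(\ee^{i\sigma t}-1)F_1(t)$ or $F_\chi(t)$. By \eqref{four},
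$\E1_{\mathcal G}\|\rho_m\|_2^2\ll D^{-1/10}/\ell$. With probability
$1-O(D^{-1/20})$ we have $\log m\le D^{1/20}\ell$, and then
$\|\rho_m\|_1\ll(D^{1/20}\ell)^{1/2}\|\rho_m\|_2+1/\ell$. This proves (i) and
(ii), after decreasing $\kappa$.
\end{proof}

\section{Hankel Kernels}

A function $\sK$ of two positive integers is a \emph{Hankel kernel} if
$\sK(pa,d)=\sK(a,pd)$ for all primes $p\le z$. Equivalently, $\sK(a,d)$ depends
only on the smooth part of $ad$ and the rough parts of $a$ and $d$. On a
product of two finite sets we use the norms
\[
\|\sK\|_\cut=\sup_{|f|,|g|\le1}|\E_{a,d}\sK(a,d)f(a)g(d)|,\qquad
\|\sK\|_\square^4=\E_{a,a'}\big|\E_d\sK(a,d)\overline{\sK(a',d)}\big|^2 .
\]
They satisfy
$\|\sK\|_\cut^4\le\|\sK\|_\square^4\le\|\sK\|_\infty^3\|\sK\|_\cut$. For a
finite family $(\sK_\omega)$, with a probability measure on the indices,
$\|(\sK_\omega)\|_\square$ is defined by taking $(\omega,d)$ as the second
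variable.

\begin{prop}\label{shape}
Let $|\sigma|\le(\log_2N)^5$. Replacing $[X]\times[Y]$ by
$[X\ee^{-\sigma}]\times[Y\ee^\sigma]$ changes $\|\sK\|_\cut$ by $o(1)$,
uniformly over $1$-bounded Hankel kernels. It changes $\|\cdot\|_\square^4$ by
$O((\log_3N)^{-1/2})$ for any such kernel or family of such kernels.
\end{prop}

\begin{proof}
Put $\ell_i=(\log z)^{20^{-i}}$ for $0\le i<J^2$, where $J$ is the largest
integer for which all $\ell_i\ge(\log_2N)^{10}$. Then
$J\asymp(\log_3N)^{1/2}$. The primes in $(\exp(\ell_i^{1/20}),\exp(\ell_i)]$
form $J^2$ disjoint \emph{blocks}. Choose a block $B$ and a point
$(a,d)\in[X]\times[Y]$ at random, and put $u=a_B$, $v=d_B$. Let $\sK^{u,v}$ be
the restriction of $\sK$ to the points of $[X]\times[Y]$ with these $B$-parts.
We claim that, for any bounded kernel,
\begin{equation}\label{restr}
\E\|\sK^{u,v}\|_\square^4=\|\sK\|_\square^4+O(1/J),\qquad
\E\|\sK^{u,v}\|_\cut=\|\sK\|_\cut+o(1),
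\end{equation}
and that the first relation also holds for families.

Let $Q(S,S')$ be the mean of $\|\cdot\|_\square^4$ over the restrictions
obtained by fixing $a_S$ and $d_{S'}$. Then
\[
Q(S,S')=\E_{a,a'}\big\|\E[\,\sK(a,\cdot)\overline{\sK(a',\cdot)}\mid
d_{S'}]\big\|_2^2,
\]
where $a,a'$ are conditionally independent given their common $S$-part. There
is a similar formula with the variables exchanged. Hence $Q$ increases with
each of $S$ and $S'$. The centred conditional expectations of a function with
respect to independent variables are orthogonal. So Bessel's inequality and the
remark after \eqref{fl} give
$\E_iQ(S,S_i)\le Q(S,\emptyset)+O(1/J)$ for disjoint $S_1,\dots,S_J$, and
likewise in the first argument. Arrange the blocks in $J$ groups of $J$, and
let $S$ run over the unions of the groups. Then
\[
Q(\emptyset,\emptyset)\le\E_BQ(B,B)\le\E_S\E_{B\subset S}Q(S,B)
\le\E_SQ(S,\emptyset)+O(1/J)\le Q(\emptyset,\emptyset)+O(1/J).
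\]
This is the first claim.

In the second claim the lower bound is trivial. For fixed $\delta>0$, the weak
regularity lemma \cite{FK} gives $\sK=\sK_0+\sK_1$ with
$\|\sK_1\|_\cut\le\delta$, where $\sK_0$ is obtained by averaging $\sK$ over
partitions of $[X]$ and $[Y]$ into $O_\delta(1)$ cells. The first claim gives
$\E\|\sK_1^{u,v}\|_\cut\ll\delta^{1/4}+o(1)$. By Bessel's inequality again,
fixing $a_B$ or $d_B$ changes the densities of the cells by $o(1)$ on average.
Thus $\E\|\sK_0^{u,v}\|_\cut=\|\sK_0\|_\cut+o(1)\le\|\sK\|_\cut+o(1)$. This
proves \eqref{restr}.

Now let $\sK$ be Hankel and put $m=uv$. Let $\phi_m(x)$ be the value of
$\|\cdot\|_\cut$, or of $\|\cdot\|_\square^4$, for the kernel $\sK(ma,d)$ on
the $B$-free integers $a\le X\ee^{-x}$, $d\le Y\ee^x/m$. The corresponding
value for $\sK^{u,v}$ is $\phi_m(\log u)$ in the first box and
$\phi_m(\log u+\sigma)$ in the second. We may discard $m>N^{1/20}$. For
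$|x|,|x'|\le\frac1{15}\log N$, \eqref{fl} gives
$|\phi_m(x)-\phi_m(x')|\ll|x-x'|+1/\log N$. On this range $\phi_m$ is therefore
within $O(1/\log N)$ of a bounded $O(1)$-Lipschitz function. The proposition
follows from Lemma \ref{div}(i) and from \eqref{restr} for both boxes.
\end{proof}

We deduce that functions in the image of a Hankel kernel can be factorised.

\begin{prop}\label{fact}
Let $\sK$ be a $1$-bounded Hankel kernel, $g$ a $1$-bounded function, and
$\theta$ a $1$-bounded, $A$-Lipschitz function on $\mathbb C$. Put
\begin{equation}\label{dual}
f(a)=\theta\big(\E_{d\in[Y]}\sK(a,d)g(d)\big)\qquad(a\in[X]).
\end{equation}
Let $P$ be sufficiently large, with $\log P\le(\log_2N)^2$. Let $\cP$ be the
set of primes in $(P,\exp((\log P)^2)]$ and let
$\cL=\sum_{p\in\cP}1/p=\log_2P+O(1)$. Then $\cP$ splits into at most
$(\log P)^4$ classes $\cC\subset[P_\cC,2P_\cC]$, where $P_\cC=\min\cC$, and
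there are $1$-bounded functions $\psi_\cC$ on $[X/\max\cC]$, such that
\[
\E_{a\in[X]}\Big|f(a)-\frac1\cL\sum_\cC\sum_{p\in\cC,\ p\mid a}
\psi_\cC(a/p)\Big|^2\ll_A\cL^{-1/8}.
\]
\end{prop}

\begin{proof}
Averages over primes are taken with weights $1/p$. Divide $\cP$ into
$O(\cL(\log P)^2)$ intervals $I$ whose end points have ratio at most
$1+1/\cL$, and let $Q_I$ be the right end point of $I$. Each
$\sK_p(a,d)=\sK(pa,d)=\sK(a,pd)$ is a Hankel kernel. On a given box, regard it
as an operator between the normalised $L^2$ spaces. Put
$\Gamma_p=\sK_p\sK_p^*$ and $\Gamma_I=\E_{p\in I}\Gamma_p$. In the
Hilbert--Schmidt norm,
\begin{equation}\label{var}
\E_{p\in I}\|\Gamma_p-\Gamma_I\|^2
=\E_{p\in I}\|\sK_p\|_\square^4-\|(\sK_p)_{p\in I}\|_\square^4 .
\end{equation}
On the box $[X]\times[Y/Q_I]$, the entry $\Gamma_p(a,a')$ is within $O(1/\cL)$
of the mean of $F(d)=\sK(a,d)\overline{\sK(a',d)}$ over the multiples of $p$ in
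$[Y]$. The dual Tur\'an--Kubilius inequality \cite[Ch.~4]{El} gives
\[
\sum_{p\in\cP}p^{-1}\big|\E_{d\in[Y],\,p\mid d}F(d)-\E_{d\in[Y]}F(d)\big|^2\ll1.
\]
So on these boxes the mean of \eqref{var} over $I$ is $O(1/\cL)$. Since
$\cL\ll\log_3N$, Proposition \ref{shape} shows that it is $O(\cL^{-1/2})$ on
the boxes $[X/Q_I]\times[Y]$. We use the latter boxes from now on.

The operator $\Gamma_I$ is positive and has trace at most $1$. Its eigenvectors
with eigenvalue at least $\cL^{-1/4}$ span a space $V_I$ of dimension at most
$\cL^{1/4}$. Let $y_p$ be the component of $\sK_pg$ orthogonal to $V_I$. Then
\[
\|y_p\|^2=\langle\sK_pg,y_p\rangle\le\langle\Gamma_py_p,y_p\rangle^{1/2}
\le\big(\cL^{-1/4}+\|\Gamma_p-\Gamma_I\|\big)^{1/2}\|y_p\|,
\]
and so $\E_{p\in\cP}\|y_p\|^2\ll\cL^{-1/4}$. The unit ball of $V_I$ has a
$(1/\cL)$-net with at most $(3\cL)^{2\cL^{1/4}}\le\log P$ points. Classify the
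primes $p\in I$ by a point $x_\cC$ of the net nearest to $\sK_pg$, and put
$\psi_\cC=\theta\circ x_\cC$ on $[X/Q_I]$. As $f(pa)=\theta(\sK_pg(a))$ there,
we obtain
\[
\E_{p\in\cP}\E_{a\in[X/p]}|f(pa)-\psi_{\cC(p)}(a)|\ll_A\cL^{-1/8}.
\]
If $\omega(a)$ counts the prime factors of $a$ in $\cP$, then
$\E|\omega/\cL-1|^2\ll1/\cL$ by the Tur\'an--Kubilius inequality. The
difference in the statement therefore has mean modulus $O_A(\cL^{-1/8})$. It is
pointwise at most $2+|\omega/\cL-1|$, so its mean square obeys the same bound.
\end{proof}

The kernels arising from \eqref{eq} are unbounded, and we need bounded models
for them. Let $\mathcal H$ be the convex hull of the kernels $f(a)g(d)$ with
$f,g$ $1$-bounded. Let $\cT$ be the set of kernels $\Phi$ supported on
$[X]\times[Y]$ such that, for all smooth $u,v$, the kernel $\Phi(ua,vd)$ on
pairs of rough integers lies in $\mathcal H$. Both sets are convex and closed
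under products and conjugation.

\begin{prop}\label{model}
For $\eps>0$ and $L\ge1$ there is an $M=M(\eps,L)$ with the following property.
Suppose that $s(k)\le L$ and
$|G(n)|\le|\{(b,c)\in[X]\times[Y]:n\pm bc=k\}|$ for all $n$. Then there is a
Hankel kernel $\sK$ with $|\sK|\le M$ and
\[
\Big|\sum_{a,d}\big(G(ad)-\sK(a,d)\big)\Phi(a,d)\Big|\le\eps XY
\qquad\text{for all }\Phi\in\cT.
\]
\end{prop}

\begin{proof}
We may assume that $|k|\le2XY$ and, by symmetry, that $X\le Y$. We first find a
majorant for most of $G$. Let $\eta$ be small in terms of $\eps$ and $L$, and
let $B$ be the set of primes up to $y=N^\eta$ not dividing $k$. Lemma \ref{div}
applies to $B$. Call $(b,c)$ \emph{typical} if
\[
b>\eta X,\qquad c>\eta Y,\qquad b_k,c_k\le1/\eta,\qquad b_B,c_B\le N^{1/100}.
\]
By \eqref{kpart} and Markov's inequality, each condition fails on a set of
density $O(L\eta^{1/2})$. By Lemma \ref{sol}(ii), the other pairs occur in at
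most $\eps XY/4$ points of $\cS_k^\pm$.

Fix the first member $b$ of a typical pair. Let $\rho(n)$ be the number of
solutions of $ad\equiv k$ modulo $n$, so that
$\rho(n)=\rho(n_k)\varphi(n/n_k)$. Let $n=be$, where $e\le N^{1/50}$ is
composed of primes of $B$. Completion of sums and Weil's bound for Kloosterman
sums give
\[
|\{(a,d)\in[X]\times[Y]:ad\equiv k\ (\mathrm{mod}\ n)\}|
=XY\rho(n)/n^2+O\big(n^{1/2+o(1)}(1+Y/n)\big).
\]
The error is $O(YN^{-1/6})$. For $v\le N^{1/100}$ composed of primes of $B$,
sift the integers $(ad-k)/bv$ by $B$, using an upper bound sieve of level
$N^{1/100}$. The local densities are $1/p$ or $(p-1)/p^2$. We find
$O_\eta(Y\pi_B(v))$ points of $\cS_k^\pm$ with this $b$ and with $c_B=v$. The
sieve also shows that $O(X\pi_B(u))$ integers $b\le X$ have
$b_B=u\le N^{1/100}$. Hence typical pairs with $b_B=u$, $c_B=v$ occur in
$O_\eta(XY\pi_B(u)\pi_B(v))$ points.

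Call a typical pair \emph{good} if $(b_B,c_B)$ has the property in Lemma
\ref{div}(iii). If $D$ is large in terms of $\eta$ and $\eps$, then all but
$\eps XY/2$ points of $\cS_k^\pm$ have $(b,c)$ good. Consider the good pairs
with a given product $bc$, and put $m=(bc)_B\le N^{1/50}$. There are
$O_\eta(1)$ choices for $b/b_B$, because $bc/m$ has $O_\eta(1)$ divisors. For
each choice, $\log b_B$ lies in an interval of length $\log(1/\eta)$. So there
are $O_{\eta,D}(\tau(m)/\log N)$ such pairs. At a cost of $\eps XY/2$ we may
therefore assume that $|G|\le C\nu$, where $C=C(\eps,L)$ and
\[
\nu(n)=\frac1{\log N}\sum_{\substack{e\le N^{1/50}\\ \gcd(e,k)=1}}
1_{n\equiv k\ (\mathrm{mod}\ e)}
=\frac1{\log N}\sum_{e\le N^{1/50}}\frac1{\varphi(e)}
\sum_{\chi\bmod e}\overline\chi(k)\chi(n).
\]

Let $R$ be the set of rough integers in a dyadic interval $[Z,2Z)$ with
$Z\ge N^{1/4}$. Then $|R|\asymp Z/\log z$. For $1$-bounded $f$ we have
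\begin{equation}\label{ls}
\sum_{q\le N^{1/50}}q^{-1/4}\sideset{}{^*}\sum_{\chi\bmod q}
|\E_{a\in R}f(a)\chi(a)|^2\ll1,
\end{equation}
the inner sum being over primitive characters. For $q>\sqrt z$ this follows
from the usual large sieve. For $q\le\sqrt z$ it follows from the large sieve
for sifted sequences \cite[Th\'eor\`eme~8]{Bo}, which states that
$\sum_{q\le z}\log(z/q)\sum_\chi^*|\sum_{a\in R}f(a)\chi(a)|^2\ll(Z+z^2)|R|$.

Let $m$ be smooth and consider $\nu(mad)$ on a product $R\times R'$ of two such
sets. In the formula for $\nu$ write $e=qr$, where $q$ is the conductor of
$\chi$, and use $\varphi(e)\ge\varphi(q)\varphi(r)$. The terms with $q\le Q$
are $O(Q)$ pointwise. By \eqref{ls} for each $r$, the other terms have cut norm
$O(Q^{-1/2})$. Thus $\E\nu\ll1$ and
$\E\nu|\Phi|^2\ll Q\,\E|\Phi|+Q^{-1/2}$ for $\Phi\in\mathcal H$. Now use
$|\Phi|\le\delta+|\Phi|^2/\delta$, with $\delta$ small and then $Q$ large. This
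gives an $M=M(\eps,L)$ such that
\[
|\E\,G(mad)\Phi(a,d)|\le M\,\E|\Phi|+\eps/16\qquad(\Phi\in\mathcal H).
\]
By the minimax theorem,
\[
\min_{|\sK_m|\le M}\ \max_{\Phi\in\mathcal H}\Re\,\E\big(G(mad)-\sK_m\big)\Phi
=\max_{\Phi\in\mathcal H}\big(\Re\,\E\,G(mad)\Phi-M\,\E|\Phi|\big)\le\eps/16 .
\]
Choose a minimiser $\sK_m$ on each $R\times R'$. For smooth $u,v$ and rough
$a,d$ put $\sK(ua,vd)=\sK_{uv}(a,d)$, or $0$ if $(a,d)$ lies in no such
product. This is a Hankel kernel. Sum the last inequality over those $u,v,R,R'$
for which $uR\times vR'$ meets $[X]\times[Y]$. These sets are disjoint and lie
in $[2X]\times[2Y]$, so the total error is at most $\eps XY/4$. The integers
with rough part below $2N^{1/4}$ have density $o(1)$, and contribute $o(XY)$ by
Lemma \ref{sol}(ii).
\end{proof}

\section{The Bound on Average}

In this section and the next, $h$ is $L$-tame and may vary with $N$. A
$1$-bounded function on $[X]$ or $[Y]$, also varying with $N$, is
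\emph{uniform} if, for each fixed $K$, it is not $K$-structured once $N$ is
large. Uniformity survives conjugation and restriction to a progression of
bounded difference or to the integers prime to a divisor of $h$. By partial
summation it also survives multiplication by a $1$-bounded function of bounded
total variation. Throughout this section $q$ is a positive divisor of $h$, with
$h/q$ bounded.

\begin{prop}\label{avg}
For $\eps>0$ there is an $H_0=H_0(\eps,L)$ with the following property. Let
$H\ge H_0$ be a fixed integer. Let $f_1,\dots,f_4$ be $1$-bounded and supported
on integers prime to $q$, and let one of them be uniform. Then, for either
sign,
\[
\limsup_{N\to\infty}\frac1{HXY}\Big|\sum_{j\in[H]}\ \sum_{\cS_{\pm jq}}
f_1(a)f_2(b)f_3(c)f_4(d)\Big|\le\eps .
\]
\end{prop}

We may assume that $q\le XY$. Write $\xi=(\chi,t)$, where $\chi$ is a character
modulo $q$, and put $\xi(n)=\chi(n)n^{it}$ and $\int d\xi=\sum_\chi\int dt$.
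Consider reduced fractions $r$ with numerator at most $Z$ and denominator at
most $Z'$, both prime to $q$. Within one residue class modulo $q$, their
logarithms are at least $q/ZZ'$ apart. Orthogonality and the mean value theorem
for spaced frequencies give
\begin{equation}\label{mv}
\int_{|t-t_0|\le U}\Big|\sum_rx_r\xi(r)\Big|^2d\xi\ll(qU+ZZ')\sum_r|x_r|^2 .
\end{equation}
The next lemma adapts the argument of \cite{MR} to fractions.

\begin{lem}\label{lad}
Let $f$ be as in \eqref{dual}, let $g_0$ be uniform on $[Y]$, and let $e\ge1$
be fixed. Put
\[
R(\xi)=\frac1{XY}\sum_{\gcd(a,c)=e}f(a)g_0(c)\xi(a)\overline{\xi(c)} .
\]
For $\delta>0$ there is an $H_1=H_1(\delta,A,e)\ge1$ such that, with
$U=XY/qH_1$, we have $\limsup_N\int_{|t|\le U}|R|^2d\xi\le\delta$.
\end{lem}

\begin{proof}
All integrals below are restricted to $|t|\le U$. Let $w>e$ be large and fixed.
Define $P_1<\dots<P_J$ by $\log P_J=(\log_2N)^2$ and
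$\log P_{j-1}=(\log_2P_j)^2$, stopping at the last term that is at least $w$.
Then $P_1$ is bounded in terms of $w$, and we choose $H_1$, depending only on
$w$, to exceed $\exp((\log P_1)^2)$. Apply Proposition \ref{fact} to each
$P_j$. We obtain classes \emph{of level $j$} and numbers $\cL_j$. These satisfy
$\cL_j\ge2^{j-1}\cL_1$, and $\cL_1\to\infty$ with $w$. For a class $\cC$ of
level $j$ put
\[
S_\cC(\xi)=\frac1{P_\cC}\sum_{p\in\cC}\xi(p),\qquad
R_\cC(\xi)=\frac{P_\cC}{\cL_jXY}\sum_{\gcd(a,c)=e}
\psi_\cC(a)g_0(c)\xi(a)\overline{\xi(c)} .
\]
We claim that
\begin{equation}\label{app}
\int\Big|R-\sum_{\cC\text{ of level }j}S_\cC R_\cC\Big|^2d\xi
\ll_A\cL_j^{-1/8}.
\end{equation}
By \eqref{mv}, we may replace $f$ by its approximation from Proposition
\ref{fact}. Since $p>e$, we have $\gcd(pa,c)=e$ exactly when $\gcd(a,c)=e$ and
$p\nmid c$. It remains to bound the terms of $\sum S_\cC R_\cC$ with $c=pc'$.
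In these, $\gcd(a,c')=e$, and the coefficient of $\xi(a/c')$ is at most
$(\cL_jXY)^{-1}$ times the number of $p$ with $pa\le X$ and $pc'\le Y$. The
squares of these coefficients sum to at most
$(\cL_j^2XY)^{-1}\sum_{p,p'}\max(p,p')^{-2}\ll(\cL_jXY)^{-1}$. Now \eqref{mv}
gives \eqref{app}.

Put $\alpha_j=(1-2^{-j})/1000$. Let $\cE_j$ be the set of $\xi$ for which
$|S_\cC(\xi)|\le P_\cC^{-\alpha_j}$ for every $\cC$ of level $j$, and let
$\cE_0=\emptyset$. We shall show that, for $w$ large,
\begin{equation}\label{step}
\int_{\cE_j\setminus\cE_{j-1}}\Big|\sum_{\cC\text{ of level }j}
S_\cC R_\cC\Big|^2d\xi\ll1/\cL_j .
\end{equation}
For $j=1$, \eqref{mv} and the choice of $H_1$ give $\int|R_\cC|^2\ll1$. The
left side is then $\ll(\log P_1)^8P_1^{-2\alpha_1}$, which suffices.

Let $j\ge2$. At each point of $\cE_j\setminus\cE_{j-1}$, some class $\cC'$ of
level $j-1$ has $|S_{\cC'}|>P_{\cC'}^{-\alpha_{j-1}}$. Fix $\cC$ and $\cC'$.
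Write $P=P_\cC$, $Q=P_{\cC'}$, $\ell=\lceil\log P/\log Q\rceil$ and
$Z=(2Q)^\ell$. The corresponding part of $\int|S_\cC R_\cC|^2$ is at most
\begin{equation}\label{amp}
P^{-2\alpha_j}(PQ)^{2\alpha_{j-1}}\int|S_{\cC'}^\ell R_\cC|^2d\xi .
\end{equation}
Here $S_{\cC'}^\ell R_\cC$ is a sum of terms $\xi(nr)$, with coefficients at
most $\ell!\,P/(Q^\ell XY)$. In these terms $n\le Z$, and $r$ is a reduced
fraction with numerator at most $X/P$ and denominator at most $Y$.

We count the coincidences $nr=n'r'$. Write $n/n'=n_1/n_2$ and $r=a/c$ in lowest
terms, and put $e_1=\gcd(c,n_1)$, $e_2=\gcd(a,n_2)$. Then $r'$ has numerator
$n_1a/e_1e_2$ and denominator $n_2c/e_1e_2$. The size conditions on $r$ and
$r'$ together force $a\le(X/P)(e_1e_2/n_1)^{1/2}$ and
$c\le Y(e_1e_2/n_2)^{1/2}$. As $e_2\mid a$ and $e_1\mid c$, there are at most
$(XY/P)\tau(n_1)\tau(n_2)(n_1n_2)^{-1/2}$ choices of $r$. The sum of this over
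$n,n'\le Z$ is $\ll(XY/P)Z(\log Z)^3$. Since $Z\ge P$, \eqref{mv} yields
\[
\int|S_{\cC'}^\ell R_\cC|^2d\xi\ll4^\ell(\ell!)^2(\log Z)^3 .
\]
We have $\log_2P\asymp\cL_j$ and $\cL_j^2\ll\log Q\ll\cL_j^4$. So this bound,
the factor $Q$, and the numbers of classes are all $P^{O(1/\cL_j)}$. Hence
\eqref{amp} is at most $P^{-2^{-j}/500+O(1/\cL_j)}$. This proves \eqref{step},
because $\cL_j\ge2^{j-1}\cL_1$. By \eqref{app} and \eqref{step}, the union of
the $\cE_j$ contributes $O_A(\cL_1^{-1/8})$ to $\int|R|^2$. This is at most
$\delta$ when $w$ is large.

Let $\cE$ be the remaining set. On $\cE$, some class of level $J$ has
$|S_\cC|>P_\cC^{-1/1000}$. With $\ell=\lceil\log(XY)/\log P_\cC\rceil$,
\eqref{mv} gives $\int|S_\cC|^{2\ell}\ll2^\ell\ell!=N^{o(1)}$. So $\cE$ has
measure at most $N^{1/500+o(1)}$. We use Heath-Brown's bound
$L(\frac12+it,\chi)\ll_\eps(q(2+|t|))^{3/16+\eps}$ \cite{HB}. By Mellin
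inversion it gives, for $Z\ge N^{2/5-1/200-o(1)}$ and $\xi,\xi'\in\cE$,
\[
\sum_{a\ge1}\ee^{-a/Z}\xi(a)\overline{\xi'(a)}
\ll1_{\chi=\chi'}\,Z\ee^{-|t-t'|}+ZN^{-1/100+o(1)} .
\]
The integral of this over $\xi'\in\cE$ is $O(Z)$. Duality and Schur's test, as
in the Hal\'asz--Montgomery inequality, now give
\begin{equation}\label{hm}
\int_\cE\Big|\sum_{a\le Z}x_a\xi(a)\Big|^2d\xi\ll Z^2\qquad(|x_a|\le1).
\end{equation}
By M\"obius inversion, $R=\sum_n\mu(n)A_{en}C_{en}$, where
\[
A_m=X^{-1}\sum_{m\mid a}f(a)\xi(a),\qquad
C_m=Y^{-1}\sum_{m\mid c}g_0(c)\overline{\xi(c)} .
\]
The terms with $n>N^{1/200}$ total $O(N^{-1/200})$ pointwise, hence $o(1)$ in
$L^2(\cE)$. For the others, \eqref{hm} gives $\|A_m\|_{L^2(\cE)}\ll1/m$. Also
$\sup_\cE|C_m|\le1/m$, and this supremum is $o(1)$ for fixed $m$ because $g_0$
is uniform. Thus $\|R\|_{L^2(\cE)}=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{avg}]
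By symmetry let $f_3$ be the uniform function. Write $\Lambda(f_1)$ for the
normalised sum in the statement. It equals $\E_{a,d}G(ad)f_1(a)f_4(d)+o(1)$,
where $G$ is the mean over $j\in[H]$ of
$G_j(n)=\sum_{n-bc=\pm jq}f_2(b)f_3(c)$. By Lemma \ref{sol}(i), the $j$ with
$s(j)>L'$ contribute $O(L/L')$ to the cut norm of $G(ad)$. Apply Proposition
\ref{model} to the other $G_j$, and average. We obtain a Hankel kernel $\sK$
within $\eps$ of $G(ad)$ in cut norm. It is bounded in terms of $\eps$ and $L$,
\emph{independently of $H$}. Put $D(a)=\E_{d\in[Y]}\sK(a,d)f_4(d)$ and
$f=\overline D/\max(|D|,\eps)$. Then $f$ has the form \eqref{dual} with
$A=A(\eps,L)$, and
\[
|\Lambda(f_1)|\le\E|D|+\eps+o(1)\le\E fD+2\eps+o(1)\le|\Lambda(f)|+3\eps+o(1).
\]

In $\Lambda(f)$ all four variables are still prime to $q$, since
$ad\equiv bc\pmod q$. The remaining condition is $0<\pm(ad/bc-1)\le Hq/bc$. Let
$\eta>0$ be small. Discard the terms with $b\le\eta X$, with $c\le\eta Y$, or
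with $ad/bc<\eta^2$. Discard also those in which $e=\gcd(a,c)$ or
$e'=\gcd(b,d)$ exceeds $1/\eta$; note that $e$ and $e'$ divide $j$. Split the
ranges of $b$ and $c$ into intervals $(b_0,(1+\eta)b_0]$ and
$(c_0,(1+\eta)c_0]$, and replace $Hq/bc$ by $Hq/b_0c_0$. This adds only terms
with $H<j\le(1+\eta)^2H$. By Lemma \ref{sol}, these steps change $\Lambda(f)$
by $O_L(\eta^{1/2})$.

Fix one of the $O_\eta(1)$ choices of $e,e',b_0,c_0$, and let $g_0$ be the
restriction of $f_3$ to the interval for $c$. The size condition now says that
$\log(a/c)-\log(b/d)$ lies in an interval $I$ of length
$\lambda\ll_\eta Hq/XY$. For a reduced class $\rho$ modulo $q$, let
$\Delta_\rho(x)$ be the sum of $f(a)g_0(c)$ over the pairs with
\[
\gcd(a,c)=e,\qquad a\equiv\rho c\ (\mathrm{mod}\ q),\qquad\log(a/c)\in x+I .
\]
Within a class the numbers $\log(a/c)$ are at least $q/XY$ apart, and so are
the numbers $\log(b/d)$. In particular, $\Delta_\rho$ changes by $O(1)$ over
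that distance. With $R$ as in Lemma \ref{lad}, Plancherel's theorem gives
\begin{align*}
\sum_{\gcd(b,d)=e'}|\Delta_{b/d}(\log(b/d))|^2
&\ll XY+\frac{XY}q\sum_\rho\int|\Delta_\rho(x)|^2dx\\
&\ll XY+\frac{(XY)^3}{q\varphi(q)}\int|R(\xi)|^2\min(\lambda,1/|t|)^2d\xi .
\end{align*}
Use Lemma \ref{lad} for $|t|\le U$, and \eqref{mv} on intervals of length
$XY/q$ for $|t|>U$. The result is $\ll_{\eta,L}XY(\delta H^2+H_1^2)$ for large
$N$. By Cauchy--Schwarz in $(b,d)$,
\[
\limsup|\Lambda(f)|\le O_L(\eta^{1/2})+O_{\eta,L}(\delta^{1/2}+H_1/H),
\]
where $H_1$ is now the maximum over $e\le1/\eta$. Choosing $\eta$, then
$\delta$, then $H_0$ gives the proposition with $4\eps$ in place of $\eps$.
\end{proof}

\section{Proof of the Bound}

Let $\Omega_r(a,b,c,d)$ equal $r$ if $a\equiv b$ and $c\equiv d\pmod r$, and
$0$ otherwise. Put
\[
\Lambda_j^*=\frac1{XY}\sum_{\cS_{jh}}f_1(a)f_2(b)f_3(c)f_4(d)\,\Omega_j .
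\]
For fixed $j$ and $r\mid j$, Lemma \ref{sol}(i) with $(x,y)=(a-b,c-d)/r$ gives
\begin{equation}\label{mass}
\sum_{\cS_{jh}}\Omega_r\ll s(jh)XY .
\end{equation}

\begin{prop}\label{cong}
For $\eps>0$ there is a $T_0=T_0(\eps,L)$ with the following property. If
$T\ge T_0$ is a fixed integer, the $f_i$ are $1$-bounded and one of them is
uniform, then $\limsup_N|\E_{j\in[T]}\Lambda_j^*|\le\eps$.
\end{prop}

\begin{proof}
We choose $L'$, $\delta$, $w$ and $T_0$ in this order, with $w\ge L'\ge L$.
Call $j$ \emph{regular} if $jh$ is $L'$-tame. The largest square dividing $jh$
is at most $L^2\gcd(j,h)^2$ times the largest square dividing $j$. So, by
\eqref{kpart}, the proportion of irregular $j\in[T]$ tends to $0$ as
$L'\to\infty$, uniformly in $T$ and $h$. By \eqref{mass} and Cauchy--Schwarz we
can fix $L'$ so that these $j$ contribute at most $\eps/4$, whichever weights
$\Omega_r$ with $r\mid j$ they carry.

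Put $W=(w!)^3$, $j'=\gcd(j,W)$, $j''=j/j'$, $h'=\gcd(h,W)$ and $q=|h|/h'$. The
prime factors of $q$ exceed $w$, and so do those of $j''$ when $j$ is regular.
Our aim is to replace $\Omega_j$ by $\Omega_{j'}$.

Let $B$ be the set of primes in $(\exp((\log z)^{1/20}),z]$ not dividing $h$.
Write a pair of positive integers as $(ua_1,vd_1)$, where $u,v$ are the
$B$-parts. Its \emph{fibre} is the set of pairs $(u'a_1,v'd_1)$ with $u'v'=uv$
and $\lfloor\log u'\rfloor=\lfloor\log u\rfloor$. Moving $(a,d)$ or $(b,c)$
within its fibre preserves $ad-bc$. All the sums below are over solutions for
which the fibres of $(a,d)$ and $(b,c)$ meet $[X]\times[Y]$. These fibres lie
in $[3X]\times[3Y]$. Apply Proposition \ref{model} on that box, with $G$ equal
to its stated majorant. For regular $j$ and non-negative $\Phi\in\cT$ it gives
\begin{equation}\label{tr}
\sum_{ad-bc=jh}\Phi(a,d)\le M\sum_{a,d}\Phi(a,d)+\delta XY,
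\qquad M=M(\delta,L').
\end{equation}
The same holds with $(b,c)$ in place of $(a,d)$.

Let $\chi$ be a non-principal character modulo $T!$. The mean of $\chi(u')$
over a fibre has the form $\phi_{uv}(\log u)$, where $\phi_m$ is constant
between consecutive integers. Its mean square is
$\E\chi(u)\overline{\phi_{uv}(\log u)}$. By Lemma \ref{div}(i), $\log u$ is
asymptotically equidistributed modulo $1$. We may therefore smooth the jumps of
$\phi_m$, and Lemma \ref{div}(ii) shows that this mean square is $o(1)$. Hence
$u'$ is equidistributed up to $o(1)$ among the units modulo $T!$ on every
fibre, apart from fibres containing $o(XY)$ pairs in all. The exceptional
fibres are defined by a condition on $(u,v)$. So \eqref{tr}, with $\delta$
arbitrarily small, shows that they occur in $o(XY)$ solutions. As $T$ is fixed,
we may ignore them.

Along its fibre, $(b,c)$ thus runs uniformly modulo $j$ through the pairs
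$(\mu b,\mu^{-1}c)$, with $\mu$ a unit. Let $j$ be regular and $r\mid j$.
Suppose that $\Omega_r\ne0$ for some $\mu$. Then $e=\gcd(b,c,r)$ also divides
$a$ and $d$, so $e^2\mid jh$ and $e\le L'$. Moreover $\mu$ is determined modulo
$r/e$. Therefore
\begin{equation}\label{fib}
\text{the mean of $\Omega_r$ over the fibre of $(b,c)$ is at most }
r/\varphi(r/e)+o(1)\ll_{L'}1 .
\end{equation}
The same holds for the fibre of $(a,d)$.

Let $E_r$ denote averaging over the part of a fibre on which
$u'\equiv u\pmod r$. Put $\Phi(a,d)=f_1(a)f_4(d)$ and $\Psi(b,c)=f_2(b)f_3(c)$.
Since $\Omega_r$ is constant on these parts,
\begin{equation}\label{proj}
\sum\Phi\Psi\,\Omega_r=\sum(E_r\Phi)(E_r\Psi)\,\Omega_r\qquad(r\mid j).
\end{equation}
Put $\Theta_j=E_j\Phi-E_{j'}\Phi$. On a fibre, expand $E_{T!}\Phi$ in
characters of $u'$ modulo $T!$. Up to $o(1)$, the function $\Theta_j$ consists
of the terms whose conductor divides $j$ but not $j'$. For regular $j$ such a
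conductor exceeds $w$, and so divides at most $T/w$ elements of $[T]$.
Parseval's identity gives
\[
\frac1T\sum_{j\text{ regular}}\ \sum_{a,d}|\Theta_j(a,d)|^2\ll XY/w+o(XY).
\]
Each $E_r\Phi$ lies in $\cT$, hence so does $|\Theta_j|^2/4$. By \eqref{fib},
replacing $E_j\Phi$ by $E_{j'}\Phi$ in \eqref{proj} with $r=j$ costs
$O_{L'}(\sum_{ad-bc=jh}|\Theta_j(a,d)|)$. By Cauchy--Schwarz and \eqref{tr},
this is $\ll_{L'}(M/w+\delta)^{1/2}XY$ on average over $j$. We treat $\Psi$ in
the same way, and are left with $\sum(E_{j'}\Phi)(E_{j'}\Psi)\Omega_j$.

Suppose that $abcd$ is prime to $j''$. Since $ad\equiv bc\pmod{j''}$, exactly
one unit $\mu$ modulo $j''$ satisfies $\mu b\equiv a$ and $\mu^{-1}c\equiv d$.
So applying $E_{j'}$ in $(b,c)$ turns $\Omega_j$ into
$(j''/\varphi(j''))\Omega_{j'}+o(1)$. Put $\beta_j=\sum_{p\mid jh,\,p>w}1/p$,
whose mean over $j$ is $O(Lw^{-1/2})$. We have
$j''/\varphi(j'')=1+O_{L'}(\beta_j)$. The condition $\gcd(abcd,j''q)>1$ is
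constant on fibres. By \eqref{fib} and Lemma \ref{sol}(ii), the solutions
satisfying it have weight $O_{L'}(\beta_j^{1/2}XY)$ under either $\Omega_j$ or
$\Omega_{j'}$.

Now use \eqref{proj} with $r=j'$ and restore the irregular $j$. If $\delta$ is
small and $w$ is large, we find that $\E_{j\in[T]}\Lambda_j^*$ is within
$3\eps/4+o(1)$ of
\[
\frac1{TXY}\sum_{j\in[T]}\ \sum_{\cS_{jh},\ \gcd(abcd,q)=1}
f_1(a)f_2(b)f_3(c)f_4(d)\,\Omega_{\gcd(j,W)} .
\]
Write $jh=\pm nq$, where $n\le Th'$. As $q$ is prime to $W$, the residues of
$a,b,c,d$ modulo $W^2$ determine whether $h'\mid n$, and if so they determine
the weight. The last expression is therefore a combination of at most $W^8$
averages of the kind in Proposition \ref{avg}, with $H=Th'$ and with
coefficients at most $W^2$. Here $h'$ takes only finitely many values. The upper
limit of its modulus is at most $\eps/4$ if $T_0$ is large enough.
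\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the theorem fails for some $\eps$ and $L$, there is a sequence of
counterexamples with $K\to\infty$. Since $P$ may consist of one point, $N=XY$
tends to infinity along it. Passing to a subsequence and using symmetry, we may
assume that the sign is constant and that $f_2$ is uniform.

Let $T$ be a large fixed integer, and put $G(n)=\sum_{n\pm bc=h}f_2(b)f_3(c)$.
The kernel $G(ad)$ has cut norm at least $\eps$ on $[X]\times[Y]$. Apply
Proposition \ref{model} on $[X]\times[TY]$, with error $\eps XY/4$. Apply
Proposition \ref{shape} to the bounded model, with $\sigma=\log T$, and then
return to $G$. We obtain $1$-bounded functions $f$ on $[X/T]$ and $g$ on $[TY]$
such that
\[
\Big|\sum_{ad\pm bc=h}f(a)f_3(c)F(b,d)\Big|\ge\frac{\eps XY}3,
\qquad F(b,d)=f_2(b)g(d).
\]
With $(x,y)=(a,\mp c)$ the equation reads $xd-yb=h$. It is preserved when
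$(x,y)$ is added to $(b,d)$. So we may replace $F(b,d)$ by
$\E_{j\in[T]}F(b+jx,d+jy)$, letting $b,d$ run over the integers with
$|b|\le2X$, $|d|\le2TY$. By Lemma \ref{sol}(i) there are $O_L(XY)$ terms,
uniformly in $T$. Let $V\ge0$ be smooth, equal to $1$ on $[-1,1]$, and
supported on $[-2,2]$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\eps^2XY\ll_L\frac1T\sum_{|j|<T}\Big(1-\frac{|j|}T\Big)C_j,
\end{equation}
where
\[
C_j=\sum_{xd-yb=h}V(Tx/X)V(y/Y)F(b+jx,d+jy)\overline{F(b,d)} .
\]
We have $C_{-j}=\overline{C_j}$, and $C_j\ll_LXY$ by Lemma \ref{sol}(i). So the
terms with $|j|\le\eta T$ contribute $O_L((\eta+1/T)XY)$ to \eqref{cs}.

For $j>\eta T$ put $\tau=j/T$, and take $a=b+jx$ and $c=d+jy$ as new variables.
They satisfy $ad-bc=jh$, and $x,y$ are integers exactly when $\Omega_j\ne0$.
The cut-off becomes $V((a-b)/\tau X)V((c-d)/\tau TY)$. Fourier inversion gives
\[
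C_j=XY\iint\tau\,\widehat V(\tau\alpha)\widehat V(\tau\beta)\,
\Lambda_j^*(\alpha,\beta)\,d\alpha\,d\beta .
\]
Here $\Lambda_j^*(\alpha,\beta)$ is formed with $(X,TY)$ in place of $(X,Y)$.
The weights on $a$ and $c$ are $f_2(a)\ee^{2\pi i\alpha a/X}$ and
$g(c)\ee^{2\pi i\beta c/TY}$, and those on $b$ and $d$ are their conjugates.
For fixed $\alpha$ and $T$ the first weight is uniform, also for the new box.

As a function of $\tau\in[\eta,1]$, the factor
$(1-\tau)\tau\widehat V(\tau\alpha)\widehat V(\tau\beta)$ has supremum and
variation $O_\eta((1+\alpha^2)^{-1}(1+\beta^2)^{-1})$. Suppose that
$\eta T\ge T_0(\delta,L)+1$. Sum by parts in $j$ and apply Proposition
\ref{cong} to the partial sums. By \eqref{mass} and Fatou's lemma, the upper
limit may be taken under the integral. Then \eqref{cs} gives
$\eps^2\ll_L\eta+1/T+O_\eta(\delta)$. Choosing $\eta$, then $\delta$, then $T$,
we reach a contradiction.
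\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Replace the functions $1_{A_i}$ by the constants $\alpha_i$ one at a time, and
apply Theorem \ref{main} with $\eps/4$ to each difference.
\end{proof}

Let us justify the examples that follow Theorem \ref{count}. For fixed $h$ the
function $\mu$ is uniform, by the Vinogradov--Korobov zero-free region, and
this gives \eqref{mob}. The centred indicator function of an irrational Beatty
sequence is approximated in mean by sums of exponentials with irrational
frequencies. It is thus uniformly orthogonal, on progressions of bounded
difference, to all $1$-bounded multiplicative functions \cite{MV}. The main
term for $ad+bc=p$ is $\gg p$, because each coprime pair
$a,c\in[0.5\sqrt p,0.9\sqrt p]$ gives a solution with $1\le b\le a$.

\section{Counterexamples}

\begin{proof}[Proof of Theorem \ref{ex}]
(i) Each coprime pair $c,d\in[X]$ with $d\ge2$ gives a solution, so there are
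$\gg X^2$ solutions. By Lemma \ref{sol}(ii), there is an $\eta>0$ such that
nine tenths of them have $bc\ge\eta^2X^2$. Take $\delta=\eta^2/10$. For these
solutions $0<t\log(ad/bc)\le1/10$, so the real part of the sum is $\gg X^2$.
The second assertion follows from van der Corput's third derivative test, since
$t+t'\asymp X^2$.

(ii) Let $A$ consist of the non-zero quadratic residues modulo $p$ in $[X]$.
Burgess's estimate \cite[Ch.~12]{IK} gives the stated distribution. A solution
in $A$ would make $-1$ a square modulo $p$.
\end{proof}

\section{Gaps in Product Sequences}

\begin{proof}[Proof of Theorem \ref{gap}]
Let $X\to\infty$ along a sequence on which $|\cB\cap[X]|/X\to\beta$ and the
density of $\cB\cap[X]$ in each residue class converges. The limits define a
measure on the profinite integers $\widehat{\mathbb Z}$. It has a density
$\rho$ with respect to Haar measure, with $0\le\rho\le1$ and $\int\rho=\beta$.
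The set $\{\rho>0\}$ has measure at least $\beta$. So two of its translates by
$0,1,\dots,\lfloor1/\beta\rfloor$ meet in positive measure. Hence there are a
positive integer $h\le1/\beta$ and a $\gamma>0$ such that $\rho(x)$ and
$\rho(x+h)$ both exceed $\gamma$ on a set of positive measure. By martingale
convergence, there is an $x$ such that, for all large $w$, the limiting
relative densities of $\cB$ in the classes $x$ and $x+h$ modulo $w!$ exceed
$\gamma$.

Consider the pairs $c,d\in[X]$ with $c\equiv x$ and $d\equiv x+h\pmod{w!}$. The
proportion of them with a common prime factor exceeding $w$ is $O(1/w)+o(1)$.
For the others $\gcd(c,d)$ divides $h$, provided $w$ is large. Fixing $w$ large
in terms of $\gamma$ and $h$, we obtain $\gg X^2$ pairs $c,d\in\cB\cap[X]$ with
$\gcd(c,d)\mid h$ and $d>h$. For each of them choose $a\in[c]$ with
$ad\equiv h\pmod c$. Then $b=(ad-h)/c$ lies in $[d]$.

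Thus $ad-bc=h$ has $\gg X^2$ solutions in $[X]$ with $c,d\in\cB$. By
hypothesis, $1_\cA-\alpha$ is uniform. Two applications of Theorem \ref{main}
show that requiring $a,b\in\cA$ multiplies the number of these solutions by
$\alpha^2$, up to $o(X^2)$. So there are infinitely many pairs $ad$, $bc$ of
terms of $\cA.\cB$ with difference $h\le1/\beta$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BC} S. Bettin and V. Chandee, Trilinear forms with Kloosterman
fractions, \emph{Adv. Math.} 328 (2018), 1234--1262.
\bibitem{BKLM} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, On
approximability of satisfiable $k$-CSPs: VI, arXiv:2411.15133.
\bibitem{Bo} E. Bombieri, \emph{Le grand crible dans la th\'eorie analytique
des nombres}, Ast\'erisque 18, 1974.
\bibitem{CM} J. Chapman and A. Mudgal, Counting solutions to the quadratic
determinant equation, arXiv:2605.15434.
\bibitem{CL} J. Cilleruelo and T. H. L\^e, On a question of S\'ark\"ozy on gaps
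of product sequences, arXiv:0910.1884.
\bibitem{CRR} J. Cilleruelo, D. S. Ramana and O. Ramar\'e, The number of
rational numbers determined by large sets of integers, arXiv:0903.2714.
\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, Representations by the
determinant and mean values of $L$-functions, \emph{London Math. Soc. Lecture
Note Ser.} 237 (1997), 109--115.
\bibitem{El} P. D. T. A. Elliott, \emph{Probabilistic Number Theory I},
Springer, 1979.
\bibitem{FK} A. Frieze and R. Kannan, Quick approximation to matrices and
applications, \emph{Combinatorica} 19 (1999), 175--220.
\bibitem{Go} W. T. Gowers, Decompositions, approximate structure, transference,
and the Hahn--Banach theorem, \emph{Bull. London Math. Soc.} 42 (2010),
573--606.
\bibitem{HB} D. R. Heath-Brown, Hybrid bounds for Dirichlet $L$-functions II,
\emph{Quart. J. Math.} 31 (1980), 157--167.
\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l, Expansion, divisibility and
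parity, arXiv:2103.06853.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer.
Math. Soc., 2004.
\bibitem{MT} H. Maier and G. Tenenbaum, On the set of divisors of an integer,
\emph{Invent. Math.} 76 (1984), 121--128.
\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, Multiplicative functions in
short intervals, \emph{Ann. of Math.} 183 (2016), 1015--1056.
\bibitem{MV} H. L. Montgomery and R. C. Vaughan, Exponential sums with
multiplicative coefficients, \emph{Invent. Math.} 43 (1977), 69--82.
\bibitem{O1} OpenAI, Ordinary two-point correlations of multiplicative
functions, preprint, September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, The joint Dickman law for consecutive integers, preprint,
September 2026, github.com/openai/math.
\bibitem{RTTV} O. Reingold, L. Trevisan, M. Tulsiani and S. Vadhan, Dense
subsets of pseudorandom sets, \emph{Proc. 49th FOCS} (2008), 76--85.
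\bibitem{Sa} A. S\'ark\"ozy, Unsolved problems in number theory,
\emph{Period. Math. Hungar.} 42 (2001), 17--35.
\bibitem{Ta} T. Tao, The logarithmically averaged Chowla and Elliott
conjectures for two-point correlations, \emph{Forum Math. Pi} 4 (2016), e8.
\bibitem{Wa} M. N. Walsh, Shifted convolutions of divisor functions,
arXiv:2610.40439.
\end{thebibliography}
\end{document}
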